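\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}

\title{Uniqueness of cylindrical one-phase cones without stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
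\subjclass[2020]{35R35}
\keywords{Free boundary, variational solutions, cylindrical cones, \L ojasiewicz inequality}

\begin{document}

\begin{abstract}
We prove uniqueness, with a rate, of cylindrical blow-ups of Lipschitz stationary solutions of the one-phase problem. The cross-section is a cone in $\R^n$ with isolated singularity which has no resonant Jacobi fields, and which no other entire solution approaches at a power rate faster than $|x|^{1-n/2}$. We assume no minimality, stability or integrability, and nothing about the singular set of the solution.

We verify both conditions for the axially symmetric cones in dimensions $3\le n\le 6$, which are unstable. In particular, the product of the Alt--Caffarelli cone with $\R^{d-3}$ is the unique blow-up wherever it occurs, in every dimension $d$, and the convergence is polynomial.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

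The one-phase problem is the basic model of an interface determined by an overdetermined boundary condition. It asks for a function $u\ge0$ on $B_1\subset\R^d$ such that
\[
\Delta u=0\quad\text{in }\Omega_u:=\{u>0\},\qquad |\nabla u|=1\quad\text{on }\partial\Omega_u\cap B_1 .
\]
This is the Euler--Lagrange system of the Alt--Caffarelli energy $\int(|\nabla u|^2+\chi_{\Omega_u})$. The free boundary of a minimizer is smooth outside a small rectifiable set \cite{AC,DS,EE}, which is empty in dimension three \cite{CJK} and may be non-empty in dimension seven \cite{DJ}. Critical points can have conical singularities already in $\R^3$ \cite{AC}. In higher dimensions their singularities therefore need not be isolated.

We work with \emph{variational solutions}, that is, Lipschitz functions which are harmonic where positive and stationary under inner variations (Definition \ref{def:var}). Their theory is due to Weiss \cite{We} and to Kriventsov and Weiss \cite{KW}. At a free boundary point $X_0$, the rescalings $u_{\rho,X_0}(X):=\rho^{-1}u(X_0+\rho X)$ subconverge to $1$-homogeneous solutions, called \emph{blow-ups}. This follows from the monotonicity in $\rho$ of $W(u_{\rho,X_0})$, where
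\[
W(u):=\int_{B_1}\big(|\nabla u|^2+\chi_{\Omega_u}\big)-\int_{\partial B_1}u^2 .
\]
We write $\Theta(u,X_0):=\lim_{\rho\to0}W(u_{\rho,X_0})$ and $u_\rho:=u_{\rho,0}$.

Whether the blow-up depends on the subsequence is well understood when some blow-up has an \emph{isolated} singularity. In that case uniqueness was proved by Engelstein, Spolaor and Velichkov \cite{ESV} for minimizers, and by Engelstein, Restrepo and Zhao \cite{ERZ} for non-degenerate weak solutions and cones that are integrable through rotations. Carducci and Velichkov \cite[Theorem 1.1]{CV} then proved it for all variational solutions and all such cones. Their rate is logarithmic in general and polynomial for integrable cones. Here we extend their theorem to blow-ups that are singular along a linear subspace.

\subsection{Main results}
Let $d=n+k$ with $n\ge3$ and $k\ge1$, and write $X=(x,y)\in\R^n\times\R^k$. Throughout, $b$ is a non-flat one-phase cone in $\R^n$ with isolated singularity. We use the same letter for the \emph{cylinder} $b(x,y):=b(x)$, which is singular along the axis $\{x=0\}$. Our two hypotheses concern only the cross-section. Jacobi fields are recalled in Section \ref{sec:graphs}.

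\begin{definition}\label{def:hyp}
The cone $b$ is \emph{non-resonant} if every Jacobi field of $b$ in $\R^n$ that is homogeneous of an integer degree $\gamma\in[1-\frac n2,0]$ is a translation $e\cdot\nabla b$.

The cone $b$ is \emph{rigid} if $U=b$ is the only variational solution in $\R^n$ such that
\begin{equation}\label{eq:fast}
\int_{B_\rho}(U-b)^2\,dx=O(\rho^\beta)\quad\text{as }\rho\to\infty,\quad\text{for some }\beta<2 .
\end{equation}
\end{definition}

\begin{theorem}[Uniqueness of the blow-up]\label{thm:main}
Let $b$ be non-resonant and rigid, and let $u$ be a variational solution in $B_1\subset\R^{n+k}$ with Lipschitz constant $L$. If the cylinder $b$ is a blow-up of $u$ at $0$, then it is the only one, and for some $\rho_0>0$
\[
\|u_\rho-b\|_{L^\infty(B_1)}\le C|\log\rho|^{-\alpha}\qquad\text{for all }\rho\in(0,\rho_0).
\]
Here $C=C(d,b,L)$ and $\alpha=\alpha(d,b,L)>0$. If the cross-section is integrable in the sense of \cite[Definition 4.1]{CV}, the estimate holds with $\rho^\alpha$ in place of $|\log\rho|^{-\alpha}$.
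\end{theorem}

The estimate is uniform in the base point, and this gives information on the singular set.

\begin{theorem}[Structure of the singular set]\label{thm:structure}
Let $b$ be non-resonant and rigid. There is $\delta=\delta(d,b,L)>0$ with the following property. Let $u$ be a variational solution in $B_1$ with Lipschitz constant $L$ and $\|u-b\|_{L^2(B_1)}\le\delta$, and let
\[
S:=\{X\in\partial\Omega_u\cap\overline B_{1/2}:\ \Theta(u,X)\ge W(b)\}.
\]
Then $u$ has a unique blow-up $b_X$ at every $X\in S$. It is a cylinder with $k$-dimensional axis over a cone with isolated singularity, $W(b_X)=W(b)$, and
\[
\|u_{\rho,X}-b_X\|_{L^\infty(B_1)}\le C|\log\rho|^{-\alpha}\qquad\text{for all }\rho\in(0,1/4].
\]
Moreover, $S$ is contained in a $k$-dimensional $C^{1,\log}$ graph. If the cross-section is integrable, the rate is $\rho^\alpha$ and the graph is $C^{1,\alpha}$.
\end{theorem}

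The closest results concern minimal hypersurfaces. Simon \cite{Si94} proved uniqueness of cylinders over strictly minimizing, strictly stable cones, under integrability and non-resonance conditions. The resonant quadratic cones in $\R^8$ were treated by Sz\'ekelyhidi \cite{Sz} and by Firester, Tsiamis and Wang \cite{FTW} for $k=1$, and by Huang and Zhao \cite{HZ} for all $k$ (see also \cite{C33}). In these works the cross-section is minimizing, so the Hardt--Simon foliation is available. A second approach of Simon \cite{Si93,Si95} needs no minimality, but applies where the singular set has no large holes. For cylindrical cones in the Alt--Phillips problem, see \cite{CT}.

In Theorem \ref{thm:main} the cross-section may be unstable and non-integrable, and the singular set of $u$ may have holes at every scale. Rigidity takes the place of strict minimality, and unlike the latter it makes sense for unstable cones.

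\subsubsection{The axially symmetric cones}
For each $n\ge3$ let $b_n$ be the non-flat cone that is invariant under $O(n-1)\times O(1)$, see \cite{AC,CJK} and \eqref{eq:bn}. The cone $b_3$ is the Alt--Caffarelli cone. Up to rotations, it is the only cone in $\R^3$ whose link is an annulus \cite[Corollary 8.11]{PZ}. For these cones we obtain an unconditional result.

\begin{theorem}\label{thm:axial}
Let $3\le n\le6$. Then $b_n$ is non-resonant, rigid and integrable. Consequently, let $u$ be any variational solution in an open subset of $\R^d$, $d>n$. At every point where some blow-up of $u$ is a rotation of the cylinder over $b_n$, the blow-up is unique and is attained at a polynomial rate. Near each of its points, the set of such points is contained in a $C^{1,\alpha}$ submanifold of dimension $d-n$.
\end{theorem}

One would like to have Theorem \ref{thm:main} for every cross-section, as in \cite{CV} for $k=0$. We do not prove this. We do not know whether all cones are rigid, and our method does not treat resonances.

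\subsection{Main ideas of the proof}
We measure the failure of $u$ to be a cylinder, and to be a cone, by
\[
\cT(u):=\min_{\Pi}\int_{B_1}|\nabla_\Pi u|^2,\qquad \cD(u):=\int_{B_1}(X\cdot\nabla u-u)^2,
\]
where $\Pi$ ranges over the $k$-dimensional subspaces of $\R^d$. Let $\vartheta\in(0,\frac12]$ be the \L ojasiewicz exponent of the cross-section given by \cite{CV}, and set $q:=2-2\vartheta\in[1,2)$. Theorems \ref{thm:main} and \ref{thm:structure} follow by iterating the next inequality.

\begin{theorem}[Decay inequality]\label{thm:decay}
Let $b$ be non-resonant and rigid. There are $\delta,C>0$, depending on $d,b,L$, such that every variational solution $u$ in $B_1$ with Lipschitz constant $L$, with $\|u-b\|_{L^2(B_1)}\le\delta$ and with $W(u_{1/32})\ge W(b)$ satisfies
\[
\cT(u_{1/32})+W(u_{1/32})-W(b)\le\tfrac14\cT(u)+C\,\cD(u_{1/2})^{1/q}.
\]
\end{theorem}

In particular, a cone close to $b$ is either a cylinder or has strictly smaller energy.

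The proof is by linearization. An unstable cone has Jacobi fields of size $|x|^{1-n/2}$ that oscillate in $\log|x|$. They generate infinitely many $1$-homogeneous Jacobi fields on the cylinder when $k\ge2$, and some for every $k$. None of them comes from a rotation, and there are no barriers to exclude them. Our main observation is that they have \emph{strictly negative energy}, once the energy near the axis is computed from a Pohozaev identity in the $x$ variables. Concentration of $|\nabla_yu|^2$ on the axis has negative energy as well. Both are thus ruled out by the inequality $W(u_\rho)\ge W(b)$. The use of stationarity in the cross-sectional directions, together with a \L ojasiewicz inequality on the cross-section, goes back to Simon \cite{Si95}. A signed term at the axis, of a different and nonlinear origin, is central in \cite{Sz,HZ}.

Two further ingredients are needed. The first is a non-concentration estimate for $u-b$, which we derive from rigidity by compactness. The second removes the integrability assumption. We average the slices of $u$ to get an approximate cone whose error is almost quadratic, and we apply the \L ojasiewicz inequality of \cite{CV} to this average.

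The rigidity of $b_n$ is a Liouville theorem for possibly singular solutions. For minimal hypersurfaces asymptotic to quadratic cones, symmetry was proved in \cite{SS,Ma}, and it reduces the problem to an ODE. Here we prove symmetry by an infinitesimal form of Brock's continuous Steiner symmetrization \cite{Br} (see \cite{CWZ} for its use in overdetermined problems). A two-dimensional free boundary problem remains, and we settle it by a nodal domain argument.

\subsection{Structure of the paper}
Section \ref{sec:var} collects facts on variational solutions, and Section \ref{sec:graphs} describes solutions close to the cylinder away from the axis. Non-concentration is proved in Section \ref{sec:nc}, the averaged cone is built in Section \ref{sec:avg}, and the sign of the energy is computed in Section \ref{sec:sign}. Section \ref{sec:axial} treats the cones $b_n$. The theorems are proved in Section \ref{sec:proofs}.

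\section{Variational solutions}\label{sec:var}

\subsection{Monotonicity and compactness}
We write $e(u):=|\nabla u|^2+\chi_{\Omega_u}$ and $\omega_d:=|B_1|$.

\begin{definition}\label{def:var}
A function $u\ge0$ on an open set is a \emph{variational solution} with Lipschitz constant $L$ if it is $L$-Lipschitz, harmonic in $\Omega_u$, and
\begin{equation}\label{eq:stat}
\int\big(e(u)\dive\xi-2\nabla u\cdot D\xi\,\nabla u\big)=0\qquad\text{for all vector fields }\xi\in C^1_c .
\end{equation}
It is \emph{classical} in an open set if, in that set, $\Omega_u$ is a smooth domain lying on one side of its boundary, $u$ is smooth on $\overline\Omega_u$, and $|\nabla u|=1$ on $\partial\Omega_u$. The points near which $u$ is not classical are \emph{singular}. A \emph{cone with isolated singularity} is a non-zero $1$-homogeneous solution that is classical outside the origin.
\end{definition}

Testing the Laplace equation with $f(u-\eps)_+$ gives
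\begin{equation}\label{eq:outer}
\int\big(f|\nabla u|^2+u\nabla u\cdot\nabla f\big)=0\qquad\text{for all }f\in C_c^1 ,
\end{equation}
and the monotonicity formula of \cite{We} reads
\begin{equation}\label{eq:weiss}
\rho\frac{d}{d\rho}W(u_\rho)=2\int_{\partial B_1}(X\cdot\nabla u_\rho-u_\rho)^2 .
\end{equation}

\begin{proposition}\label{prop:kw}
\begin{itemize}
\item[(i)] At free boundary points, $\Theta(u,X)\in[\omega_d/2,\omega_d]$. If $\Theta(u,X)<\omega_d$, every blow-up $u_0$ at $X$ is non-zero and $\Theta(u,X)=W(u_0)=|\Omega_{u_0}\cap B_1|$.
\item[(ii)] Let $u_j$ be variational solutions with a common Lipschitz constant that converge locally uniformly, in a connected open set, to $u\not\equiv0$. Then $u$ is a variational solution, $u_j\to u$ in $H^1_{\rm loc}$, $\chi_{\Omega_{u_j}}\to\chi_{\Omega_u}$ in $L^1_{\rm loc}$, and the free boundaries converge locally in the Hausdorff distance.
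\item[(iii)] In \textup{(ii)}, if $u$ is classical near a compact set, then so is $u_j$ for large $j$, and there the graphs of $u_j|_{\overline\Omega_{u_j}}$ converge smoothly, as manifolds with boundary.
\end{itemize}
\end{proposition}

Parts (i) and (ii) are from \cite{KW}, see also \cite[Section 2]{CV}. (If a blow-up vanishes, the limit of the characteristic functions is constant by \eqref{eq:stat}, which forces $\Theta=\omega_d$.) Part (iii) follows from (ii) and \cite{DS,KN}, as shown in the proof of \cite[Lemma 6.2]{CV}.

\subsection{Weighted energies}
We write $x=r\theta$ with $r=|x|$ and $\theta\in\Sp:=\Sp^{n-1}$, and $p=(r,y)$. We set $\cC_\rho:=\{r<\rho,\ |y|<\rho\}$ and
\[
Y:=\nabla_yu,\qquad Z:=x\cdot\nabla_xu-u,\qquad R:=X\cdot\nabla u-u=Z+y\cdot Y .
\]
The \emph{slices} of $u$ are the functions $\phi_p(\theta):=r^{-1}u(r\theta,y)$, and the spherical energy is
\[
\cF(\phi):=\int_{\Sp}\big(|\nabla_\theta\phi|^2-(n-1)\phi^2+\chi_{\{\phi>0\}}\big).
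\]
For a weight $F\in C_c^\infty(\R^d)$ that depends only on $p$, define
\[
\cW_F(u):=\int\Big(F\,e(u)+\frac{F_r}{r}\,u^2\Big)\,dX .
\]

\begin{lemma}\label{lem:weights}
Let $u$ be a variational solution, and let $f,G$ be such weights.
\begin{itemize}
\item[(i)] If $F=nf+rf_r$, then $\displaystyle \cW_F(u)=2\int\Big(-f|Y|^2+\frac{f_r}{r}Z^2+Z\,\nabla_yf\cdot Y\Big)\,dX$.
\item[(ii)] If $G$ vanishes near the axis, then $\displaystyle \cW_G(u)=\int G\,\cF(\phi_p)\,r^{n-1}dp+\int G\Big(\frac{Z^2}{r^2}+|Y|^2\Big)dX$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\xi=(fx,0)$ in \eqref{eq:stat} and use \eqref{eq:outer}. This gives
\[
\int Fe(u)=2\int\big(-f|Y|^2+Z\,\nabla f\cdot\nabla u\big),\qquad\text{where}\quad \nabla f\cdot\nabla u=\frac{f_r}r(Z+u)+\nabla_yf\cdot Y .
\]
Since $2Zu=x\cdot\nabla_xu^2-2u^2$, an integration by parts shows that $2\int\frac{f_r}rZu=-\int\frac{F_r}ru^2$. This proves (i). For (ii), write $e(u)=(\phi+r\phi_r)^2+|\nabla_\theta\phi|^2+\chi_{\{\phi>0\}}+|Y|^2$, note that $r\phi_r=Z/r$, and integrate the term $2r\phi\phi_r$ by parts in $r$.
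\end{proof}

\section{Graphs over the cylinder}\label{sec:graphs}

\subsection{Jacobi fields}
A \emph{Jacobi field} of a classical solution $u$ is a solution of
\begin{equation}\label{eq:jacobi}
\Delta v=0\quad\text{in }\Omega_u,\qquad\partial_\nu v=Hv\quad\text{on }\partial\Omega_u,
\end{equation}
where $\nu$ is the outer normal and $H=-\partial_{\nu\nu}u$. For singular solutions, no condition is imposed on the singular set. The partial derivatives of $u$ and the function $R$ are Jacobi fields.

The set $D:=\{b>0\}\cap\Sp$ is a smooth connected domain. Let $\lambda_1<\lambda_2\le\dots$ and $\varphi_1,\varphi_2,\dots$ be the eigenvalues and the $L^2(D)$-orthonormal eigenfunctions of $-\Delta_\theta$ with the condition $\partial_\nu\varphi=H\varphi$, and let
\[
\mu_i:=\lambda_i+(n/2-1)^2 .
\]
Then $r^\gamma\varphi_i$ is a Jacobi field of $b$ exactly when $\gamma=1-\frac n2\pm\sqrt{\mu_i}$. Only finitely many $\mu_i$ are non-positive, and $b$ is unstable when $\mu_1<0$.

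\subsection{A chart for the slices}
Since $b+|\nabla_\theta b|^2>0$ on $\overline D$, the map
\[
(\theta,\tau)\mapsto\big(\exp_\theta(-\tau\nabla_\theta b),\,(1+\tau)b(\theta)\big),\qquad\theta\in\overline D,\ |\tau|\text{ small},
\]
is a diffeomorphism onto a neighborhood of the graph of $b|_{\overline D}$ in $\Sp\times[0,\infty)$. For small $w\in C^1(\overline D)$, set $\Psi_w(\theta):=\exp_\theta(-w\nabla_\theta b)$, and define $\Phi(w):\Sp\to\R$ by
\[
\Phi(w)\circ\Psi_w=(1+w)b\quad\text{on }\overline D,\qquad\Phi(w)=0\quad\text{outside }\Psi_w(D).
\]
Every function whose graph is $C^\ell$-close to that of $b$, $\ell\ge1$, equals $\Phi(w)$ for a unique $w$ that is small in $C^\ell$. Computing the volume between two graphs in these coordinates, we find
\begin{equation}\label{eq:L1}
\|w-w'\|_{L^1(D)}\le C\|\Phi(w)-\Phi(w')\|_{L^1(\Sp)} .
\end{equation}
If $w$ depends on a parameter, then $(\partial\Phi(w))\circ\Psi_w=m(w)\,\partial w$, where $m(w)>0$ is a smooth function of $(\theta,w,\nabla_\theta w)$ and $m(0)=b+|\nabla_\theta b|^2$. The \emph{residual} of $\phi=\Phi(w)$ is the pair
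\[
\cN(w):=\Big(\big(\Delta_\theta\phi+(n-1)\phi\big)\circ\Psi_w,\ \big(|\nabla_\theta\phi|^2-1\big)\circ\Psi_w\big|_{\partial D}\Big).
\]
Its entries are smooth functions of $\theta$ and of the derivatives of $w$ up to order two and one, respectively. We have $\cN(0)=0$ and, writing $a=m(0)h$,
\[
D\cN(0)h=\big(\Delta_\theta a+(n-1)a,\ -2(\partial_\nu a-Ha)\big).
\]
The functional $\cF\circ\Phi$ is smooth near $0$ in $C^1(\overline D)$. The first variation of $\cF$ is $-2\int(\Delta_\theta\phi+(n-1)\phi)\,\partial\phi$ plus the boundary integral of $1-|\nabla_\theta\phi|^2$ against the normal velocity. Hence
\begin{equation}\label{eq:variations}
|D(\cF\circ\Phi)(w)h|\le C\|\cN(w)\|_{C^0}\|h\|_{C^0},\qquad\tfrac12D^2(\cF\circ\Phi)(0)[h,h]=\cQ(m(0)h),
\end{equation}
where $\cQ(a):=\int_D(|\nabla_\theta a|^2-(n-1)a^2)-\int_{\partial D}Ha^2$.

We use the \L ojasiewicz inequality of Carducci and Velichkov in the following form.

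\begin{proposition}[\cite{CV}]\label{prop:loj}
There are $\vartheta\in(0,\frac12]$ and $C>0$ such that, with $q=2-2\vartheta$,
\[
|\cF(\Phi(w))-\cF(b)|^{q/2}\le C\|\cN(w)\|_{C^0}\qquad\text{for all $w$ small in }C^3(\overline D).
\]
If $b$ is integrable, one can take $q=1$.
\end{proposition}

This is \cite[Proposition 5.1]{CV}, combined with the bound of the reduced gradient by the $L^2$ norms of the two entries of $\cN(w)$, which is shown in the proof of \cite[Lemma 6.3]{CV}.

For Sections \ref{sec:nc}--\ref{sec:sign} we fix $\beta$ such that
\begin{equation}\label{eq:beta}
q<\beta<2\qquad\text{and}\qquad 2-2\sqrt{\mu_i}<\beta\quad\text{whenever }\mu_i>0 .
\end{equation}

\subsection{Estimates away from the axis}
Suppose that $u=r\Phi(w)$ with $w=w(\theta,p)$. Then
\begin{equation}\label{eq:YZR}
(Y,Z,R)\circ\Psi_w=r\,m(w)\,\big(\nabla_yw,\ r\partial_rw,\ p\cdot\nabla_pw\big).
\end{equation}
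Let $\cP:=r^{1-n}\dive_p(r^{n+1}\nabla_p)$. We have $r\Delta u=\cP\phi+\Delta_\theta\phi+(n-1)\phi$, and on the free boundary $|\nabla u|^2=|\nabla_\theta\phi|^2+r^2|\nabla_p\phi|^2$. So the one-phase problem becomes
\begin{equation}\label{eq:system}
\cN(w)+\big(m(w)\cP w,\,0\big)=\mathcal B(w),
\end{equation}
where $\mathcal B(w)$ is a quadratic form in $r\nabla_pw$ and $r\nabla_p\nabla_\theta w$ with coefficients that are smooth in $(\theta,w,\nabla_\theta w,\nabla^2_\theta w)$. Its boundary entry is $-m(w)^2r^2|\nabla_pw|^2$. For small $w$ this is an elliptic equation with an oblique boundary condition. Its linearization at $w=0$ is \eqref{eq:jacobi} for $v=r\,m(0)w$.

An \emph{approximate cone} is a function $c=r\Phi(w_0)$ with $w_0$ independent of $p$. We set $\cR(c):=\|\cN(w_0)\|_{C^3}$. For $p=(r,y)$ let
\[
A_p:=\{(x',y'):\ |(|x'|,y')-p|<r/2\},\qquad\delta_p(g):=r^{-1-d/2}\|g\|_{L^2(A_p)} .
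\]
We denote by $\|\cdot\|_{\ell,p}$ the $C^\ell$ norm on $\overline D\times\{|p'-p|<r/4\}$, with respect to the variables $(\theta,p'/r)$.

\begin{lemma}\label{lem:local}
There are $\delta_0,C>0$, depending on $d,b,L$, such that the following holds, also for $k=0$. If $u$ is a variational solution in $A_p$ and $\delta_p(u-b)\le2\delta_0$, then $u=r\Phi(w)$ over $\{|p'-p|<r/4\}$ with $w$ smooth, and:
\begin{itemize}
\item[(i)] $\|w-w_0\|_{3,p}\le C\big(\delta_p(u-c)+\cR(c)\big)$ for every $c=r\Phi(w_0)$ with $\|w_0\|_{C^5}\le\delta_0$;
\item[(ii)] $\|\nabla_yw\|_{4,p}\le C\delta_p(Y)$ and $\|p'\cdot\nabla_{p'}w\|_{4,p}\le C\delta_p(R)$.
\end{itemize}
\end{lemma}

\begin{proof}
By scaling we may take $r=1$. By Proposition \ref{prop:kw}, if $\delta_0$ is small then $u=r\Phi(w)$ over $\{|p'-p|<2/5\}$, with $w$ small in $C^7$. By \eqref{eq:system}, $w-w_0$ solves a linear oblique derivative problem with right-hand side $-\cN(w_0)$. The local Schauder estimates, with the $L^1$ norm of the solution on the right, and \eqref{eq:L1} give (i). The same estimates for the Jacobi fields $Y$ and $R$ of $u$, together with \eqref{eq:YZR}, give (ii).
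\end{proof}

\begin{remark}\label{rem:lin}
Let $u_j=r\Phi(w_j)$ be solutions, let $c_j=r\Phi(w_{0,j})$ be approximate cones with $w_{0,j}\to0$ in $C^3$, and let $\eps_j\to0$. Suppose that $(w_j-w_{0,j})/\eps_j$ is locally bounded in $C^3$ and that $\|\cN(w_{0,j})\|_{C^0}=o(\eps_j)$. By \eqref{eq:system}, a subsequence of $(w_j-w_{0,j})/\eps_j$ converges in $C^2_{\rm loc}$ to $v/(r\,m(0))$, where $v$ is a Jacobi field of the cylinder. By \eqref{eq:YZR} and dominated convergence,
\[
\frac{u_j-c_j}{\eps_j}\to v,\qquad\frac{Y_j}{\eps_j}\to\nabla_yv,\qquad\frac{Z_j}{\eps_j}\to Z_v:=x\cdot\nabla_xv-v
\]
in $L^2_{\rm loc}$ away from the axis. Here the limits are extended by zero outside $\Omega_b$.
\end{remark}

\section{Non-concentration along the axis}\label{sec:nc}

The next estimate is the only place where rigidity is used.

\begin{proposition}\label{prop:nc}
Let $b$ be rigid. There are $\delta_1,C>0$, depending on $d,b,L$, such that for every variational solution $u$ in $\cC_8$, every approximate cone $c=r\Phi(w_0)$ with $\|w_0\|_{C^5}\le\delta_1$, and every $\sigma>0$,
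\[
\int_{\cC_6\cap\{r<\sigma\}}(u-c)^2\le C\sigma^\beta\Big(\int_{\cC_8}\big((u-c)^2+|Y|^2\big)+\cR(c)^2\Big).
\]
\end{proposition}

We first prove a version centered at one point of the axis.

\begin{lemma}\label{lem:nc}
Let $b$ be rigid. There are $\delta_1,C>0$ such that for every variational solution $u$ in $B_1$ and every $c$ as above, the function $h(\rho):=\rho^{-k-\beta}\int_{B_\rho}(u-c)^2$ satisfies
\[
\sup_{0<\rho\le1}h(\rho)\le C\Big(h(1)+\sup_{0<\rho\le1}\rho^{2-k-\beta}\int_{B_\rho}|Y|^2+\cR(c)^2\Big).
\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails for $u^j$ and $c_j$, with $C=j$ and $\delta_1=1/j$. Since $\beta<n$, we have $h_j(\rho)\to0$ as $\rho\to0$. So $h_j$ attains its maximum at some $\rho_j$, and $\rho_j\to0$ because $h_j(\rho_j)>jh_j(1)$. Let
\[
u_j:=(u^j)_{\rho_j},\qquad M_j^2:=\int_{B_1}(u_j-c_j)^2=\rho_j^{\beta-n-2}h_j(\rho_j),\qquad v_j:=\frac{u_j-c_j}{M_j}.
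\]
Then $\cR(c_j)=o(M_j)$, and for all $\rho\le1/\rho_j$
\begin{equation}\label{eq:vj}
\int_{B_1}v_j^2=1,\qquad\int_{B_\rho}v_j^2\le\rho^{k+\beta},\qquad\int_{B_\rho}|\nabla_yv_j|^2\le\frac1j\rho^{k+\beta-2}.
\end{equation}
Any $L^2_{\rm loc}$ limit $v$ of $v_j$ is therefore independent of $y$, and
\begin{equation}\label{eq:vgrowth}
\int_{\{|x|<\rho\}}v^2\,dx\le C\rho^\beta\qquad\text{for all }\rho>0 .
\end{equation}
We pass to a subsequence with $M_j\to M\in[0,\infty]$.

If $M>0$, the functions $v_j$ are equi-Lipschitz, and a subsequence converges locally uniformly to some $v\not\equiv0$. If $M=\infty$, then $v$ is constant, against \eqref{eq:vgrowth}. If $M<\infty$, then $U=b+Mv$ is non-zero by \eqref{eq:vgrowth}. By Proposition \ref{prop:kw} it is a variational solution in $\R^n$, and this contradicts rigidity.

If $M=0$, Lemma \ref{lem:local} and Remark \ref{rem:lin} show that a subsequence of $v_j$ converges, away from the axis, to a Jacobi field $v$. The Poincar\'e inequality in $y$ and \eqref{eq:vj} give, for $\sigma<1$,
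\[
\int_{\cC_1\cap\{r<\sigma\}}v_j^2\le C\sigma^{-k}\int_{B_{2\sigma}}v_j^2+C_\sigma\int_{B_2}|\nabla_yv_j|^2\le C\sigma^\beta+o(1).
\]
Hence $v\not\equiv0$. Each coefficient $\int_Dv\varphi_i\,d\theta$ is a combination of $r^{1-n/2\pm\sqrt{\mu_i}}$, with a logarithm if $\mu_i=0$. If $\mu_i\le0$, both terms are excluded by \eqref{eq:vgrowth} as $\rho\to\infty$, since $\beta<2$. If $\mu_i>0$, the term with the plus sign is excluded in the same way, and the other one by \eqref{eq:beta} as $\rho\to0$. Thus $v\equiv0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nc}]
We may assume $\sigma\le1/2$. Apply Lemma \ref{lem:nc} in the balls $B_1((0,y))$, $|y|<7$, to estimate $h(2\sigma)$. Bound the supremum on the right by a sum over dyadic radii, and integrate in $y$. By Fubini's theorem, the left-hand side controls $\sigma^{-\beta}\int_{\cC_6\cap\{r<\sigma\}}(u-c)^2$, while the radius $\rho$ contributes at most $C\rho^{2-\beta}\int_{\cC_8}|Y|^2$ on the right. These contributions are summable because $\beta<2$.
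\end{proof}

\section{The averaged cone}\label{sec:avg}

In this section and the next one, $b$ is rigid and $u_j$ are variational solutions in $B_{32}$, with Lipschitz constant $L$, that converge uniformly to $b$. We assume that for some positive numbers $\eps_j\to0$
\begin{equation}\label{eq:setting}
\int_{B_{16}}|Y_j|^2=O(\eps_j^2),\qquad\int_{B_{16}}R_j^2=o(\eps_j^{2q}).
\end{equation}
A single slice of $u_j$ has residual $O(\eps_j)$. This is too large for Proposition \ref{prop:loj} to be useful, and we improve it by averaging.

\begin{proposition}\label{prop:avg}
For large $j$ there are approximate cones $c_j=r\Phi(\bar w_j)$, with $\bar w_j\to0$ in $C^3$, such that:
\begin{itemize}
\item[(i)] $\|\cN(\bar w_j)\|_{C^0}=o(\eps_j)$ and $\cF(\Phi(\bar w_j))-\cF(b)=o(\eps_j^2)$;
\item[(ii)] $\int_{\cC_3\cap\{r<\sigma\}}\big((u_j-c_j)^2+Z_j^2\big)\le C\sigma^\beta\eps_j^2$ for all $\sigma>0$;
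\item[(iii)] on compact subsets of $\cC_3\setminus\{r=0\}$, $u_j=r\Phi(w_j)$ and $\|w_j-\bar w_j\|_{C^3}=O(\eps_j)$.
\end{itemize}
\end{proposition}

\begin{proof}
We drop the index $j$. All constants are independent of it.

\smallskip\noindent\textit{Step 1. A first approximation.}
Let $w_0:=w(\cdot,(1,0))$ and $c_0:=r\Phi(w_0)$. By Proposition \ref{prop:kw}, $w_0\to0$ in $C^5$. By Lemma \ref{lem:local} (ii), $\nabla_pw=O(\eps)$ in $C^4$ near $\{r=1,\ |y|\le8\}$. Hence $|\phi_{(1,y)}-\phi_{(1,0)}|\le C\eps$ for $|y|\le8$, and $\cR(c_0)\le C\eps$ by \eqref{eq:system}. For fixed $\theta$ and $y$, Hardy's inequality gives
\[
\int_0^8(\phi_{(r,y)}-\phi_{(1,y)})^2r^{n+1}dr\le C\int_0^8(\partial_r\phi)^2r^{n+3}dr=C\int_0^8Z^2r^{n-1}dr .
\]
Since $Z=R-y\cdot Y$, we get $\int_{\cC_8}(u-c_0)^2\le C\eps^2$. By Proposition \ref{prop:nc},
\begin{equation}\label{eq:nc0}
\int_{\cC_6\cap\{r<\sigma\}}(u-c_0)^2\le C\sigma^\beta\eps^2 .
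\end{equation}

\smallskip\noindent\textit{Step 2. A Whitney decomposition.}
Choose points $p_i=(r_i,y_i)$ in $\{0<r\le3,\ |y|\le3\}$ such that the balls $\{|p-p_i|<r_i/8\}$ cover this set and the sets $A_{p_i}$ have bounded overlap. Let $\psi_i$ be a partition of unity on it, supported in $\{|p-p_i|<r_i/4\}$, with $\|\psi_i\|_{3,p_i}\le C$. Put $\delta_i:=\delta_{p_i}(u-c_0)$, and call $i$ \emph{good} if $\delta_i\le\delta_0$, the constant of Lemma \ref{lem:local}. For good $i$, that lemma gives $\|w-w_0\|_{3,p_i}\le C(\delta_i+\eps)$.

For every $i$, the integral of $Z^2$ over $\{|p-p_i|<r_i/4\}$ is at most $Cr_i^{d+2}(\delta_i^2+\eps^2)$. For good $i$ this follows from \eqref{eq:YZR}. For the other indices it follows from $|Z|\le Cr+|u-c_0|$ and $\delta_i>\delta_0$. Summing and using \eqref{eq:nc0}, we obtain the bound on $Z$ in (ii).

Define
\[
\tilde w:=\sum_{i\text{ good}}\psi_i\,(w-w_0),\qquad\hat\delta(p):=\min\big\{1,\ \eps+\max\{\delta_i:\ p\in\operatorname{spt}\psi_i\}\big\}.
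\]
The scaled derivatives of $\tilde w$ up to order three are bounded by $C\hat\delta$. By \eqref{eq:nc0},
\[
\int_{\{\sigma/2<r<\sigma,\ |p|<2\}}\hat\delta^2\,r^{n-1}dp\le C\min\{\sigma^{\beta-2}\eps^2,\ \sigma^n\}.
\]
We sum over dyadic $\sigma$. Using the second bound for $\sigma<\eps$ we get the first estimate below, and using the Cauchy--Schwarz inequality on each shell we get the second:
\begin{equation}\label{eq:deltahat}
\int_{\{|p|<2\}}\hat\delta^2\,r^{n-1}dp\le C\eps^\beta,\qquad\int_{\{|p|<2\}}\hat\delta\,r^{n-1}dp\le C\eps .
\end{equation}
For $|p|<2$ and uniformly in $\theta$, we claim that
\begin{align}
\big|\cN(w_0)+D\cN(w_0)\tilde w+(m(w_0)\cP\tilde w,0)\big|&\le C\hat\delta^2,\label{eq:almost}\\
r^2|p\cdot\nabla_p\tilde w|&\le C\hat\delta^2+C\sum_{i:\,p\in\operatorname{spt}\psi_i}r_i^{-d/2}\|R\|_{L^2(A_{p_i})}.\label{eq:almost2}
\end{align}
Indeed, if $\hat\delta(p)\le\delta_0$, then $\tilde w=w-w_0$ near $p$. In this case \eqref{eq:almost} is the Taylor expansion of \eqref{eq:system} at $w_0$, and \eqref{eq:almost2} follows from Lemma \ref{lem:local} (ii). If $\hat\delta(p)>\delta_0$, both inequalities hold because their left-hand sides are bounded.

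\smallskip\noindent\textit{Step 3. Averaging.}
Fix a smooth non-increasing function $\eta$ with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. Let $\langle\cdot\rangle$ be the average in $p$ with respect to $\eta(|p|)r^{n-1}dp$, and set $\bar w:=w_0+\langle\tilde w\rangle$. By \eqref{eq:deltahat}, $\|\bar w-w_0\|_{C^3}\le C\eps$. This gives (iii) and the rest of (ii).

Since $r\nabla_p\tilde w$ is bounded, we can integrate by parts with no contribution from $\{r=0\}$:
\[
\int\eta(|p|)\,\cP\tilde w\;r^{n-1}dp=-\int\frac{\eta'(|p|)}{|p|}\,p\cdot\nabla_p\tilde w\;r^{n+1}dp .
\]
By \eqref{eq:deltahat} and \eqref{eq:almost2}, $|\langle\cP\tilde w\rangle|\le C\eps^\beta+C\|R\|_{L^2(B_{16})}$. The operator $D\cN(w_0)$ acts only on $\theta$, so it commutes with $\langle\cdot\rangle$. Averaging \eqref{eq:almost}, we conclude that
\[
\|\cN(\bar w)\|_{C^0}\le\|\cN(w_0)+D\cN(w_0)\langle\tilde w\rangle\|_{C^0}+C\eps^2\le C\eps^\beta+C\|R\|_{L^2(B_{16})}=o(\eps^q),
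\]
by \eqref{eq:beta} and \eqref{eq:setting}. Since $q\ge1$, Proposition \ref{prop:loj} gives (i).
\end{proof}

\section{The sign of the energy}\label{sec:sign}

This section contains the core of the proof.

\begin{proposition}\label{prop:sign}
In the setting \eqref{eq:setting}, suppose in addition that $b$ is non-resonant and that $W(u_j)\ge W(b)$. Then, along a subsequence, $\cT(u_j)+W(u_j)-W(b)=o(\eps_j^2)$.
\end{proposition}

Let $c_j$ be given by Proposition \ref{prop:avg}. By that proposition and Remark \ref{rem:lin}, we can pass to a subsequence such that
\begin{equation}\label{eq:conv}
\frac{u_j-c_j}{\eps_j}\to v,\quad\frac{Z_j}{\eps_j}\to Z_v,\quad\frac{Y_j}{\eps_j}\rightharpoonup\nabla_yv\quad\text{in }L^2(\cC_3),\qquad\frac{|Y_j|^2}{\eps_j^2}\,dX\rightharpoonup|\nabla_yv|^2dX+\mathfrak m ,
\end{equation}
where $\mathfrak m\ge0$ is a measure on the axis. Since $R_j/\eps_j\to0$, the Jacobi field $v$ is $1$-homogeneous, and we extend it to the whole cylinder. A dot will denote $r\partial_r$. The functions $V_i(p):=r^{n/2-1}\int_Dv\varphi_i\,d\theta$ are homogeneous of degree $n/2$ and satisfy
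\begin{equation}\label{eq:Vi}
\ddot V_i+r^2\Delta_yV_i=\mu_iV_i,\qquad\int_{\{r<\sigma,\ |y|<3\}}V_i^2\,r\,dr\,dy\le C\sigma^\beta .
\end{equation}

\subsection{Expansion of the energy}
Let $\eta=\eta(|X|)$ be as in the previous proof, and let $\eta_0(y):=\eta(|y|)$. Then
\begin{equation}\label{eq:Weta}
\cW_\eta(u)=\int_1^2|\eta'(\rho)|\,\rho^d\,W(u_\rho)\,d\rho .
\end{equation}
For $\sigma<1$ let $\zeta=\zeta_\sigma(r):=\eta(r/\sigma)$, and define
\[
I_\sigma(V_i):=\int\eta_0(y)\,|\dot\zeta_\sigma|\,\big(\mu_iV_i^2-\dot V_i^2\big)\,\frac{dr}r\,dy .
\]

\begin{lemma}\label{lem:energy}
We have
\[
\lim_{j\to\infty}\frac{\cW_\eta(u_j)-\cW_\eta(b)}{\eps_j^2}=\frac1n\lim_{\sigma\to0}\sum_iI_\sigma(V_i)-\frac2n\int\eta\,d\mathfrak m .
\]
\end{lemma}

\begin{proof}
\textit{Step 1. The limit in $j$.}
The smooth function $f_0(x,y):=\int_0^1\eta(|(tx,y)|)\,t^{n-1}dt$ solves $nf_0+\dot f_0=\eta$. Set
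\[
f:=f_0\zeta,\qquad F:=nf+\dot f=\eta\zeta+f_0\dot\zeta,\qquad G:=\eta-F .
\]
These weights are supported in $\cC_3$. Moreover $G=0$ for $r\le\sigma$, and $f=\eta/n$ on the axis. We write $\cW_\eta=\cW_F+\cW_G$ and apply Lemma \ref{lem:weights} to $u_j$ and to $b$. By Proposition \ref{prop:avg} (i), (iii) and \eqref{eq:variations}, a Taylor expansion at $\bar w_j$ shows that the slices of $u_j$ satisfy
\[
\eps_j^{-2}\big(\cF(\phi_p)-\cF(b)\big)\to\cQ(a(\cdot,p)),\qquad a:=v/r,
\]
uniformly on the support of $G$. By \eqref{eq:conv}, the limit in the statement exists and equals $Q-\frac2n\int\eta\,d\mathfrak m$, where
\[
Q=\int G\,\cQ(a)\,r^{n-1}dp+\int G\,r^2|\nabla_pa|^2\,dX+2\int\Big(-f|\nabla_yv|^2+\frac{\dot f}{r^2}Z_v^2+Z_v\nabla_yf\cdot\nabla_yv\Big)dX .
\]
In particular, $Q$ does not depend on $\sigma$.

\smallskip\noindent\textit{Step 2. The limit in $\sigma$.}
The Jacobi equation gives $\cQ(a)=\int_Da\,\cP a$. So the first two integrals add up to $-\int r^2a\nabla_pa\cdot\nabla_pG\,dX$. Since $a$ is $0$-homogeneous, $\nabla_pa\cdot\nabla_p\eta=0$, and this equals
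\[
\int r^2a\,\nabla_pa\cdot\nabla_pF\,dX=\int v\Big(\frac{\dot F}{r^2}Z_v+\nabla_yF\cdot\nabla_yv\Big)dX .
\]
All integrands are now supported in $\{r\le2\sigma\}$. As $v$, $Z_v$ and $\nabla_yv$ belong to $L^2(\cC_3)$, the terms with bounded coefficients tend to zero with $\sigma$. Uniformly in $\sigma$, we have $n\dot F=\eta_0(n\dot\zeta+\ddot\zeta)+O(r^2)$ and $n\dot f=\eta_0\dot\zeta+O(r^2)$. Let $V:=r^{n/2-1}v$, so that $r^{n/2-1}Z_v=\dot V-\frac n2V$. Then
\begin{align*}
nQ&=\int\eta_0\Big[(n\dot\zeta+\ddot\zeta)\,V\big(\dot V-\tfrac n2V\big)+2\dot\zeta\big(\dot V-\tfrac n2V\big)^2\Big]\frac{dr}r\,d\theta\,dy+o(1)\\
&=\int\eta_0\,\dot\zeta\,\big(\dot V^2-V\ddot V\big)\frac{dr}r\,d\theta\,dy+o(1),
\end{align*}
where we integrated the term with $\ddot\zeta$ by parts. We expand $V=\sum V_i\varphi_i$ and substitute $\ddot V_i$ from \eqref{eq:Vi}. After an integration by parts in $y$, the terms $r^2V_i\Delta_yV_i$ contribute at most $C\int_{\cC_3\cap\{r<2\sigma\}}(v^2+|\nabla_yv|^2)=o(1)$. Since $\dot\zeta\le0$, the lemma follows.
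\end{proof}

\subsection{Homogeneous Jacobi fields}
For $\mu_i>0$ the next lemma is the usual separation of variables on a cylinder, cf.\ \cite{Si94}.

\begin{lemma}\label{lem:modes}
Suppose that $\mu_i>0$, or that $\mu_i\le0$ and $I_\sigma(V_i)\to0$ as $\sigma\to0$. If $V_i\not\equiv0$, then $\mu_i\ge0$, the number $l:=\frac n2-\sqrt{\mu_i}$ is a non-negative integer, and $V_i=r^{\sqrt{\mu_i}}P$, where $P$ is a homogeneous polynomial of degree $l$ in $(r,y)$ that is even in $r$.
\end{lemma}

\begin{proof}
Write $\mu=\mu_i$, and expand $V_i$ in spherical harmonics $\mathcal Y$ of $y/|y|$ (in even and odd parts if $k=1$). By orthogonality, each term inherits \eqref{eq:Vi} and the hypothesis. So we may assume that $V_i=|y|^{n/2}g(\tau)\mathcal Y$, where $\tau=r/|y|$. The equation becomes $(\tau\partial_\tau)^2g+\tau^2\mathcal Lg=\mu g$, where $\mathcal L$ is a quadratic polynomial in $\tau\partial_\tau$. It has a regular singular point at $\tau=0$, with exponents $\pm\sqrt\mu$.

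If $\mu<0$ and $g\not\equiv0$, then $|\mu|g^2+(\tau g')^2$ has a positive limit as $\tau\to0$, against $I_\sigma(V_i)\to0$. If $\mu=0$, the same hypothesis excludes the logarithmic solution. If $\mu>0$, the behavior $g\sim\tau^{-\sqrt\mu}$ is excluded by \eqref{eq:Vi} and \eqref{eq:beta}. Thus $\mu\ge0$, and $\tau^{-\sqrt\mu}g$ is an analytic function of $\tau^2$ near $0$.

It follows that $P:=r^{-\sqrt\mu}V_i$ is smooth on $\{r\ge0\}\setminus\{0\}$, is homogeneous of degree $l$, and solves $\dive_p(r^{1+2\sqrt\mu}\nabla_pP)=0$. On the unit half-sphere, $P$ is an eigenfunction of the corresponding weighted Laplacian with eigenvalue $l(l+k+2\sqrt\mu)$. As for ordinary spherical harmonics, every polynomial in $(r^2,y)$ agrees on the half-sphere with a sum of homogeneous polynomial solutions. These solutions are therefore complete in the weighted $L^2$ space. The eigenvalue is a strictly increasing function of $l$ in the range $l\ge-\sqrt\mu$. Hence $l$ is a non-negative integer and $P$ is one of these polynomials.
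\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sign}]
By Lemma \ref{lem:modes}, only finitely many $V_i$ with $\mu_i>0$ are non-zero, and they satisfy $I_\sigma(V_i)\to0$. By \eqref{eq:Weta}, \eqref{eq:weiss} and Lemma \ref{lem:energy}, for some $c>0$,
\[
0\le c\limsup_{j\to\infty}\frac{W(u_j)-W(b)}{\eps_j^2}\le\lim_{\sigma\to0}\sum_{\mu_i\le0}I_\sigma(V_i)-2\int\eta\,d\mathfrak m .
\]
Every term on the right is non-positive, so all of them vanish in the limit. Thus $W(u_j)-W(b)=o(\eps_j^2)$, the convergence $Y_j/\eps_j\to\nabla_yv$ is strong in $L^2(B_1)$, and Lemma \ref{lem:modes} applies to every $i$.

Hence $v$ is a finite sum of terms $r^{1-l}P\varphi_i$, where $r^{1-l}\varphi_i$ is a Jacobi field of $b$ of integer degree $1-l\ge1-n/2$. By non-resonance, either $l=0$, or $l=1$ and $\varphi_i$ is a translation. Therefore $v=v_0(x)+(My)\cdot\nabla b(x)$ for some $n\times k$ matrix $M$. Using the plane $\{(-\eps_jMy,y):y\in\R^k\}$ in the definition of $\cT$, and the convergence $\nabla_xu_j\to\nabla b$ in $L^2(B_1)$, we get
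\[
\cT(u_j)\le\int_{B_1}|Y_j-\eps_jM^T\nabla_xu_j|^2=o(\eps_j^2).\qedhere
\]
\end{proof}

\section{The axially symmetric cones}\label{sec:axial}

In this section we work in $\R^n$. We write $x=(x',z)$ and $s=|x'|$, and we denote the latitude by $\alpha$, so that $s=r\cos\alpha$ and $z=r\sin\alpha$. On $\{s>0\}$ let
\begin{equation}\label{eq:bn}
\hat b:=c_n\Big(s\cos^{2-n}\alpha-(n-2)\,z\int_0^\alpha\cos^{2-n}\tau\,d\tau\Big).
\end{equation}
A direct computation shows that $\hat b$ is harmonic and that
\begin{equation}\label{eq:bder}
\hat b_s=c_n\cos^{2-n}\alpha,\qquad\hat b_z=-c_n(n-2)\int_0^\alpha\cos^{2-n}\tau\,d\tau .
\end{equation}
It is positive exactly on a band $\{|\alpha|<\alpha_0\}$, with $\alpha_0<\pi/2$. For a suitable $c_n>0$, its positive part is the cone $b=b_n$.

\begin{proposition}\label{prop:axial}
For $3\le n\le6$, the cone $b_n$ is non-resonant, rigid and integrable.
\end{proposition}

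\subsection{The spectrum}
On spherical harmonics of order $l$ in $x'/s$, the eigenvalue problem on $D$ is a Sturm--Liouville problem on $(-\alpha_0,\alpha_0)$ with potential $l(l+n-3)/\cos^2\alpha$. Let $\lambda_{l,1}<\lambda_{l,2}<\dots$ be its eigenvalues. The $j$-th eigenfunction has $j-1$ interior zeros. Computations similar to the following one appear in \cite{ERZ,FR}.

\begin{lemma}\label{lem:spec}
For $3\le n\le6$ we have $\lambda_{0,1}<-(n/2-1)^2$ and $\lambda_{0,2}=0$. The cone $b_n$ is non-resonant, and its $1$-homogeneous Jacobi fields are generated by rotations.
\end{lemma}

\begin{proof}
By \eqref{eq:bder}, the translations $b_z$ and $b_s$ and the rotation $zb_s-sb_z$ have one, no and one zero in $\alpha$, respectively. Hence $\lambda_{0,2}=\lambda_{1,1}=0$ and $\lambda_{1,2}=n-1$. Comparing potentials, we get $\lambda_{l,1}\ge\lambda_{1,1}+n=n$ for $l\ge2$, and $\lambda_{0,1}<-(n-2)\le-(n/2-1)^2$, because $n\le6$. The eigenfunction of $\lambda_{0,3}$ has two interior zeros, so $\lambda_{0,3}$ exceeds the first Dirichlet eigenvalue $n-1$ of $D$. Thus the only eigenvalues in $(-\infty,n-1]$ are $\lambda_{0,1}$, which gives non-real degrees, and those of the translations and of the rotations.
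\end{proof}

\subsection{Symmetry}
From now on $U$ is a variational solution in $\R^n$ that satisfies \eqref{eq:fast}, and $\kappa:=(n+2-\beta)/2>n/2$. By Lemma \ref{lem:local} with $k=0$, for large $r$ we have
\begin{equation}\label{eq:asym}
U=r\Phi(w),\qquad\|w\|_{3,r}\le Cr^{-\kappa}.
\end{equation}
By the maximum principle $\Omega_U$ has no bounded components, so it is connected. By monotonicity, $\Theta(U,\cdot)\le W(b)<\omega_n$ on the free boundary. In the plane, the only non-zero $1$-homogeneous solutions with $W<\omega_2$ are the half-plane solutions. So Proposition \ref{prop:kw} and Federer's dimension reduction show that the singular set $\Sigma$ of $U$, which is compact, has Hausdorff dimension at most $n-3$.

\begin{lemma}\label{lem:sym}
The function $U$ depends only on $s$ and $|z|$. It is non-decreasing in $s$ and non-increasing in $|z|$.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector with $e=e_n$ or $e\perp e_n$. Set $V:=U$ in the first case and $V:=-U$ in the second. Write $x=(\bar x,t)$ with $t=x\cdot e$, and let $\bar\nabla$ be the gradient in $\bar x$. It suffices to show that $V$ is even in $t$ and non-increasing in $|t|$.

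Let $\mathcal O$ be the half-space of the pairs $(\bar x,\tau)$ with $\tau>0$ in the first case and $\tau<0$ in the second. By \eqref{eq:asym}, for $(\bar x,\tau)\in\mathcal O$,
\begin{equation}\label{eq:fibre}
V(\bar x,t)\ge\tau\quad\Longrightarrow\quad|t|\le C(1+|\bar x|+|\tau|).
\end{equation}
We define a vector field on $\mathcal O$ by
\[
J(\bar x,\tau):=\sum_{(t_-,t_+)}(t_-+t_+)\big(K(\bar x,t_-)-K(\bar x,t_+)\big),\qquad K:=\big(-2\bar\nabla V,\ 1-|\nabla V|^2\big),
\]
where the sum runs over the components $(t_-,t_+)$ of $\{V(\bar x,\cdot)>\tau\}$.

\smallskip\noindent\textit{Step 1. The divergence of $J$ is non-negative.}
Over a compact subset of $\mathcal O$, the fibers $\{t:V(\bar x,t)=\tau\}$ stay in a compact subset of $\Omega_U$, where $V$ is analytic. They are finite by analyticity and \eqref{eq:fibre}. Hence $J$ is subanalytic and locally bounded. By \cite{DM}, $\mathcal O$ has a locally finite analytic stratification with the following properties. Over each stratum the points of the fiber are given by analytic functions, each of which is everywhere or nowhere a critical point of $V(\bar x,\cdot)$. There are no critical points over the open strata. Finally, $J$ extends continuously from either side to the strata of codimension one. Since $J$ is locally bounded, the strata of higher codimension do not contribute to $\dive J$.

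On an open stratum, each point $t=t(\bar x,\tau)$ of the fiber satisfies $\nabla t=(-\bar\nabla V,1)/V_t$, and the chain rule gives $\dive\,[K(\bar x,t(\bar x,\tau))]=-2\Delta V=0$. Write $\nabla V(\bar x,t_-)=(P_-,a_-)$ and $\nabla V(\bar x,t_+)=(P_+,-a_+)$, so that $a_\pm>0$. Then
\begin{equation}\label{eq:divJ}
\dive J=\mathfrak d:=\sum_{(t_-,t_+)}\Big(\frac1{a_-}+\frac1{a_+}\Big)\big(|P_--P_+|^2+(a_--a_+)^2\big)\ge0 .
\end{equation}

Now consider a stratum of codimension one. If the fibers over it contain no critical point, $J$ has no jump. Otherwise let $t_*$ be a critical point, and let $(P,0):=\nabla V(\bar x,t_*)$. Differentiating $V(\bar x,t_*)=\tau$ along the stratum, we see that $N:=(-P,1)$ is normal to it. In particular, $P$ is the same for all critical points in the fiber. We have
\[
K\cdot N=1+|P|^2-g,\qquad g:=|\nabla V-(P,0)|^2\ge0,
\]
and $g$ vanishes at the critical points. The trace of $J$ from above in $\tau$ is the sum over the components of $\{V>\tau\}$. The trace from below is the same sum over the components of $\{V\ge\tau\}$, where single points contribute nothing. Any other component $[t_0,t_h]$ of $\{V\ge\tau\}$ is divided into components of $\{V>\tau\}$ by critical points $t_1<\dots<t_{h-1}$. Its contribution to the jump of $J\cdot N$ in the direction of $N$ is
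\[
(t_h-t_1)\,g(t_0)+(t_{h-1}-t_0)\,g(t_h)\ge0 .
\]
Therefore
\begin{equation}\label{eq:distJ}
\int\xi\,\mathfrak d\le-\int J\cdot\nabla\xi\qquad\text{for all Lipschitz $\xi\ge0$ with compact support in }\mathcal O .
\end{equation}

\smallskip\noindent\textit{Step 2. We show that $\mathfrak d=0$.}
Take $\xi=\xi_1\xi_2\xi_3$ in \eqref{eq:distJ}, with factors in $[0,1]$ chosen as follows. The factor $\xi_1$ equals $1$ for $|(\bar x,\tau)|\le\rho$ and $0$ for $|(\bar x,\tau)|\ge2\rho$, and $|\nabla\xi_1|\le C/\rho$. The factor $\xi_2=\xi_2(\bar x)$ vanishes near the projection of $\Sigma$. The factor $\xi_3=\xi_3(\tau)$ equals $0$ for $|\tau|\le\eps$ and $1$ for $|\tau|\ge2\eps$, and $|\xi_3'|\le C/\eps$. By the area formula and \eqref{eq:fibre},
\begin{equation}\label{eq:count}
\int_{\{0<|\tau|<2\rho\}}\#\{t:V(\bar x,t)=\tau\}\,d\tau\le C\rho\qquad\text{for }|\bar x|\le2\rho,\ \rho\ge1 .
\end{equation}

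Over the support of $\xi_1\xi_2$ the solution is classical, so the last component of $K$ is $O(|\tau|)$. By \eqref{eq:count} and dominated convergence, the term with $\xi_3'$ tends to zero as $\eps\to0$. The projection of $\Sigma$ is $\mathcal H^{n-2}$-null in $\R^{n-1}$, so we can then let $\xi_2\to1$ a.e.\ with $\int|\nabla\xi_2|\,d\bar x\to0$. By \eqref{eq:count}, the term with $\nabla\xi_2$ disappears as well.

It remains to estimate $J$ where $\rho\le|(\bar x,\tau)|\le2\rho$, for large $\rho$. The points of these fibers satisfy $|x|\simeq\rho$. In that region, by \eqref{eq:asym}, the function $U-\hat b$ has Lipschitz constant at most $C\rho^{-\kappa}$ on $\overline\Omega_U$. The function $\hat b$ is even in $t$, and by \eqref{eq:bder} we have $|\partial_t\hat b|\ge c|t|/\rho$ in a slightly wider band. Since $U(\bar x,t_+)=U(\bar x,t_-)$,
\[
\frac c\rho\,|t_+^2-t_-^2|\le|\hat b(\bar x,t_+)-\hat b(\bar x,t_-)|\le C\rho^{-\kappa}(t_+-t_-).
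\]
Thus $|t_-+t_+|\le C\rho^{1-\kappa}$. The field $K$ built from $\pm\hat b$ is even in $t$, so also $|K(\bar x,t_-)-K(\bar x,t_+)|\le C\rho^{-\kappa}$. By \eqref{eq:count}, $\int|J||\nabla\xi_1|\le C\rho^{n-2\kappa}\to0$. Hence $\mathfrak d=0$.

\smallskip\noindent\textit{Step 3. Conclusion.}
By \eqref{eq:divJ}, on the open strata every pair satisfies $\nabla(t_-+t_+)=0$. So $t_-+t_+$ is locally a constant $2a$, and $U$ agrees with its reflection $U'$ in $\{t=a\}$ on an open subset of $\Omega_U$. By analyticity, $U=U'$ on a component of $\Omega_U\cap\Omega_{U'}$. This component is relatively closed in each of the connected sets $\Omega_U$ and $\Omega_{U'}$, so $U=U'$ everywhere. Then \eqref{eq:fast} gives $\int_{B_\rho}(b-b(\cdot-2ae))^2=O(\rho^\beta)$. For $a\ne0$ this integral is of order $\rho^n$, so $a=0$. Hence, for a dense set of $(\bar x,\tau)$, the set $\{V(\bar x,\cdot)>\tau\}$ is empty or an interval centered at $0$. The lemma follows by continuity.
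\end{proof}

\begin{lemma}\label{lem:reg}
If $U\ne b$, then $U$ is classical in $\R^n$.
\end{lemma}

\begin{proof}
The set $\Sigma$ is axially symmetric and has dimension at most $n-3$, so it lies in $\{s=0\}$. Let $B$ be a blow-up at a point $(0,z_0)\in\Sigma$. It is axially symmetric and $W(B)<\omega_n$. By the Faber--Krahn inequality, each component of $\Omega_B\cap\Sp$ has at least half the measure of $\Sp$. So there is only one component, given by an interval of latitudes. If this interval reached a pole, $B$ would be a multiple of $z$ on it, since the other solutions of the ODE are unbounded there. Then $B=(\pm z)_+$, and the point would be regular by Proposition \ref{prop:kw} (iii). Thus $B$ vanishes near both poles.

If $z_0\ne0$, then $B$ is monotone in $z$ by Lemma \ref{lem:sym}, and this forces $B\equiv0$, which is impossible. If $z_0=0$, then $B$ is even in $z$, so $B=b$. In that case $W(U_\rho)$ is constant in $\rho$, so $U$ is homogeneous and $U=b$.
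\end{proof}

\subsection{Nodal domains}
Assume that $U\ne b$. Then $Z=x\cdot\nabla U-U$ is a non-zero Jacobi field of $U$. It is smooth on $\overline\Omega_U$, axially symmetric and even in $z$, and $|Z|+r|\nabla Z|\le Cr^{1-\kappa}$ for large $r$. A \emph{nodal domain} is a component of $\{Z\ne0\}$ in $\overline\Omega_U\cap\{z\ge0\}$. The proof of the next lemma combines two standard devices for evolution equations, the dominant mode argument of \cite{MZ} and the Dirichlet quotient of \cite{AN}.

\begin{lemma}\label{lem:two}
If $3\le n\le6$, there are at least two unbounded nodal domains.
\end{lemma}

\begin{proof}
For large $r$ we have $U_s\ge c>0$ on $\overline\Omega_U$. Also $\Delta U_s=(n-2)U_s/s^2$ and $\partial_\nu U_s=HU_s$. So, in the $(s,z)$ plane, $g:=Z/U_s$ solves
\[
\dive(A\nabla g)+(n-2)s^{-2}Ag=0,\qquad A:=s^{n-2}U_s^2,
\]
with Neumann conditions on the free boundary.

In the coordinates $t+i\alpha=\log(s+iz)$, the end of $\Omega_U$ is the region $\{|\alpha|<\alpha_0+O(e^{-\kappa t})\}$. Take a bounded harmonic function on it with the values $\pm\alpha_0-\alpha$ on the two sides. By the barrier $e^{-t/2}\cos(\alpha/2)$ and Schauder estimates, it is $O(e^{-t/2})$ in $C^2$. Adding it to $\alpha$ and taking a harmonic conjugate, we get a conformal change of variables, equal to the identity up to $O(e^{-t/2})$ in $C^2$, that straightens the sides. In the new variables $G:=e^{(n/2-1)t}g$ satisfies
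\[
G_{tt}=\mathcal AG+f,\qquad G_\alpha(t,\pm\alpha_0)=0,\qquad|f|\le Ce^{-t/2}(|G|+|\nabla G|),
\]
and $|G|+|\nabla G|\to0$ because $\kappa>n/2$. Here $\mathcal A$ is the Sturm--Liouville operator in $\alpha$ that corresponds to $U=b$. Its eigenvalues are $\lambda_{0,j}+(n/2-1)^2$. By Lemma \ref{lem:spec} we can write them as $-\sigma_1^2<0<\sigma_2^2<\sigma_3^2<\dots$, with $\sigma_j>0$.

Let $G_j(t)$ and $f_j(t)$ be the coefficients of $G$ and $f$ in the eigenbasis of $\mathcal A$. Set
\[
P_1:=G_1'+i\sigma_1G_1,\qquad P_j:=\sigma_jG_j+G_j',\qquad S_j:=\sigma_jG_j-G_j'\qquad(j\ge2).
\]
Then $P_1'=i\sigma_1P_1+f_1$, $P_j'=\sigma_jP_j+f_j$ and $S_j'=-\sigma_jS_j-f_j$. In the $\ell^2$ norm,
\[
\|P\|'\ge-\|f\|,\qquad\|S\|'\le\|f\|,\qquad\|f\|\le Ce^{-t/2}(\|P\|+\|S\|).
\]
Let $M(t):=\sup_{[t,\infty)}(\|P\|+\|S\|)$, which is positive because $Z$ is analytic and non-zero. Since $\|P\|\to0$, on $[t,\infty)$ we have $\|P\|\le Ce^{-t/2}M(t)$ and $\|S\|\le\|S(t)\|+Ce^{-t/2}M(t)$. Hence, for large $t$, $M(t)\le2\|S(t)\|$ and
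\begin{equation}\label{eq:dominant}
\|P(t)\|+\|f(t)\|\le Ce^{-t/2}\|S(t)\| .
\end{equation}

Let $\Lambda:=\operatorname{diag}(\sigma_j)_{j\ge2}$, $\hat S:=S/\|S\|$ and $N:=\langle\Lambda\hat S,\hat S\rangle>0$. By \eqref{eq:dominant},
\[
N'\le-\|(\Lambda-N)\hat S\|^2+Ce^{-t},\qquad\|\hat S'\|\le\|(\Lambda-N)\hat S\|+Ce^{-t/2}.
\]
So $N$ converges, and both $\|(\Lambda-N)\hat S\|$ and $\|\hat S'\|$ are square integrable. It follows that $N\to\sigma_j$ for some $j\ge2$, and that $\hat S$ converges, up to sign, to the $j$-th basis vector. By \eqref{eq:dominant}, $G(t,\cdot)/\|S(t)\|$ converges in $H^1(-\alpha_0,\alpha_0)$, hence uniformly, to a non-zero multiple of the $j$-th eigenfunction. This eigenfunction changes sign. So $Z$ is positive along one curve going to infinity and negative along another. Since $Z$ is even in $z$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:axial}]
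By Lemma \ref{lem:spec}, only rigidity remains. Suppose that $U\ne b$. We claim that every nodal domain $A$ meets both the free boundary and the plane $\{z=0\}$.

The first assertion follows from the maximum principle, since $Z$ is harmonic, even in $z$, and tends to zero at infinity. For the second, note that $\psi:=-U_z$ is a Jacobi field. It is positive on $\overline\Omega_U\cap\{z>0\}$, by Lemma \ref{lem:sym}, the strong maximum principle and the Hopf lemma. The quotient $Z/\psi$ solves $\dive(\psi^2\nabla(Z/\psi))=0$ with Neumann conditions on the free boundary. Testing with $\xi^2\chi_AZ/\psi$, for $\xi\in C^1_c(\{z>0\})$, we get
\[
\int_A\xi^2\psi^2|\nabla(Z/\psi)|^2\le4\int_AZ^2|\nabla\xi|^2 .
\]
Suppose that $A$ misses $\{z=0\}$. Then $Z$ has a zero on the vertical segment below each point of $A$, so $|Z|\le C_\rho z$ on $A\cap B_{2\rho}$. Hence a cutoff at $z\simeq\eps$ costs at most $C_\rho\eps$, and a cutoff at $r\simeq\rho$ costs at most $C\rho^{n-2\kappa}$. Letting $\eps\to0$ and then $\rho\to\infty$, we see that $Z$ is a non-zero multiple of $\psi$ on $A$, and so on $\Omega_U$. This is impossible, because $Z$ decays at infinity and $\psi$ does not. The claim is proved.

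By Lemma \ref{lem:sym}, in the $(s,z)$ plane the set $\overline\Omega_U\cap\{z\ge0\}$ is the region between a half-line in $\{z=0\}$ and the graph of a continuous non-decreasing function of $s$. Let $A_1$ and $A_2$ be the nodal domains given by Lemma \ref{lem:two}. Each contains a simple arc that joins the half-line to the graph, and each arc cuts off a bounded part of the region. The arcs are disjoint, so one of them, say the one in $A_1$, lies in the bounded part cut off by the other. Since $A_1$ is connected and disjoint from $A_2$, it is bounded. This is a contradiction.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Suppose that the inequality fails for solutions $u^j$, with $\delta=1/j$ and $C=j$. Let $u_j:=(u^j)_{1/32}$ and
\[
\eps_j^2:=\cT(u_j)+W(u_j)-W(b)>\tfrac14\cT(u^j)+j\,\cD\big((u^j)_{1/2}\big)^{1/q}.
\]
By Proposition \ref{prop:kw}, $\eps_j\to0$. The functions $\partial_1b,\dots,\partial_nb$ are linearly independent, so the planes that realize $\cT(u^j)$ converge to the axis. After rotations that tend to the identity, we may assume that they coincide with it. Then \eqref{eq:setting} holds, and Proposition \ref{prop:sign} gives $\eps_j^2=o(\eps_j^2)$ along a subsequence, a contradiction.
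\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
\textit{Step 1. Reduction.}
By the Faber--Krahn inequality, $W(b)>\omega_d/2$. So the points of $S$ are singular, and by Proposition \ref{prop:kw} they approach the axis as $\delta\to0$. Fix $X\in S$ and replace $u$ by $u_{1/4,X}$. By Proposition \ref{prop:kw} again, the quantities $\|u-b\|_{L^2(B_1)}$, $\cT(u)$ and $W(u)-W(b)$ are then as small as we wish, and $E(\rho):=W(u_\rho)-W(b)\ge0$ for all $\rho\le1$.

\smallskip\noindent\textit{Step 2. Iteration.}
Let $\bar E(\rho):=\int_0^1\tau^{d+1}E(\tau\rho)\,d\tau\le E(\rho)$. By \eqref{eq:weiss}, $\rho\bar E'(\rho)=2\cD(u_\rho)$. Put $\rho_i:=32^{-i}$, $T_i:=\cT(u_{\rho_i})$ and $e_i:=\bar E(\rho_i)$. Note that $\cD(u_\rho)=\|\rho\partial_\rho u_\rho\|^2_{L^2(B_1)}$, and that $\cD(u_{\rho_i/2})\le2^{d+2}\cD(u_\rho)$ for $\rho\in[\rho_i/2,\rho_i]$. Therefore
\begin{equation}\label{eq:step}
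\cD(u_{\rho_i/2})+\sup_{\rho_{i+1}\le\rho\le\rho_i}\|u_\rho-u_{\rho_i}\|_{L^2(B_1)}^2\le C(e_i-e_{i+1}).
\end{equation}
As long as $u_{\rho_i}$ is close enough to $b$, Theorem \ref{thm:decay} gives
\[
T_{i+1}+e_{i+1}\le\max\big\{\tfrac12T_i,\ C(e_i-e_{i+1})^{1/q}\big\},
\]
and hence $T_{i+1}^q+e_{i+1}^q\le\frac12T_i^q+C_1(e_i-e_{i+1})$. Let $a_i:=T_i^q+(C_1+1)e_i$. We may assume that $a_0\le1$. Then
\begin{equation}\label{eq:rec}
a_i-a_{i+1}\ge\tfrac12T_i^q+e_{i+1}^q+(e_i-e_{i+1})\ge c\,a_i^q .
\end{equation}
Since $1-q/2=\vartheta$, for $a_i>0$ this yields
\[
(e_i-e_{i+1})^{1/2}\le(a_i-a_{i+1})^{1/2}\le Ca_i^{-q/2}(a_i-a_{i+1})\le C(a_i^\vartheta-a_{i+1}^\vartheta),
\]
and the outer inequality is trivial if $a_i=0$. By \eqref{eq:step}, $\|u_{\rho_{i+1}}-u\|_{L^2(B_1)}\le Ca_0^\vartheta$. If $\delta$ is small, it follows by induction that Theorem \ref{thm:decay} applies for every $i$. So $u_\rho$ converges to a limit $b_X$, and
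\[
\|u_\rho-b_X\|_{L^2(B_1)}\le Ca_i^\vartheta\qquad\text{for }\rho\le\rho_i .
\]
By \eqref{eq:rec}, $a_i\le Ci^{-1/(q-1)}$ if $q>1$, and $a_i$ decays geometrically if $q=1$. Interpolation with the Lipschitz bound gives the stated rates in $L^\infty$. Theorem \ref{thm:decay} also gives $\cT(b_X)=0$ and $W(b_X)=W(b)$. So $b_X$ is invariant along a $k$-plane $\Pi_X$. Since $b_X$ is close to $b$, the plane $\Pi_X$ is close to the axis, and $b_X$ is classical outside $\Pi_X$ by Proposition \ref{prop:kw} (iii).

\smallskip\noindent\textit{Step 3. The graph.}
We return to the original $u$, and let $\omega(\rho):=\sup_{X\in S}\|u_{\rho,X}-b_X\|_{L^\infty(B_1)}$ for $\rho\le1/4$. By Step 2, $\omega$ has the stated decay, and it is uniformly small if $\delta$ is small. Let $X,X'\in S$ with $0<\rho:=4|X-X'|\le1/4$, and let $e:=(X'-X)/\rho$. The function $h:=b_X-b_{X'}(\cdot-e)$ satisfies $|h|\le2\omega(\rho)$ in $B_{1/2}$. By homogeneity and by invariance along $\Pi_{X'}$,
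\[
e\cdot\nabla b_X=h-(\,\cdot-e)\cdot\nabla h,\qquad e'\cdot\nabla b_X=e'\cdot\nabla h\quad\text{for }e'\in\Pi_{X'} .
\]
Fix $\xi_1,\dots,\xi_n\in C_c^\infty(B_{1/2})$ with $\int\xi_i\,\partial_jb=\delta_{ij}$. The linear map $e'\mapsto(\int\xi_i\,e'\cdot\nabla b_X)_i$ is close to the projection onto $\R^n$, and its kernel is $\Pi_X$. Testing the two identities with the functions $\xi_i$, we obtain
\[
\dist(e,\Pi_X)+\dist(\Pi_X,\Pi_{X'})\le C\omega(\rho).
\]
The set $S$ is closed, by upper semicontinuity of $\Theta$, and lies near the axis. So it is a graph over a compact subset of $\R^k$, and the last estimate is the compatibility condition of Whitney's extension theorem with modulus $C|\log\rho|^{-\alpha}$, or $C\rho^\alpha$ in the integrable case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $b$ is a blow-up, $\Theta(u,0)=W(b)$, and some rescaling of $u$ satisfies the hypothesis of Theorem \ref{thm:structure} with $0\in S$. The unique blow-up at $0$ must then be $b$, and the rate follows.
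\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:axial}]
The first assertion is Proposition \ref{prop:axial}. The others follow from Theorems \ref{thm:main} and \ref{thm:structure}, because all the points in question have the same density.
\end{proof}

\begin{thebibliography}{CWZ}

\bibitem[AN]{AN} S. Agmon and L. Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. 20 (1967).

\bibitem[AC]{AC} H. W. Alt and L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981).

\bibitem[Br]{Br} F. Brock, \emph{Continuous rearrangement and symmetry of solutions of elliptic problems}, Proc. Indian Acad. Sci. Math. Sci. 110 (2000).

\bibitem[CJK]{CJK} L. A. Caffarelli, D. Jerison and C. E. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004).

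\bibitem[CWZ]{CWZ} D. Cao, J. Wei and W. Zhan, \emph{Symmetry in Serrin-type overdetermined problems}, arXiv:2506.02423.

\bibitem[CT]{CT} M. Carducci and G. Tortone, \emph{Uniqueness of the blow-up for some Alt--Phillips cones}, arXiv:2606.17015.

\bibitem[CV]{CV} M. Carducci and B. Velichkov, \emph{Uniqueness of one-phase cones with isolated singularity}, arXiv:2609.35175.

\bibitem[DS]{DS} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. 13 (2011).

\bibitem[DJ]{DJ} D. De Silva and D. Jerison, \emph{A singular energy minimizing free boundary}, J. Reine Angew. Math. 635 (2009).

\bibitem[DM]{DM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).

\bibitem[EE]{EE} N. Edelen and M. Engelstein, \emph{Quantitative stratification for some free-boundary problems}, Trans. Amer. Math. Soc. 371 (2019).

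\bibitem[ERZ]{ERZ} M. Engelstein, D. Restrepo and Z. Zhao, \emph{On the asymptotic properties of solutions to one-phase free boundary problems}, arXiv:2511.08393.

\bibitem[ESV]{ESV} M. Engelstein, L. Spolaor and B. Velichkov, \emph{Uniqueness of the blowup at isolated singularities for the Alt--Caffarelli functional}, Duke Math. J. 169 (2020).

\bibitem[FR]{FR} X. Fern\'andez-Real and X. Ros-Oton, \emph{On global solutions to semilinear elliptic equations related to the one-phase free boundary problem}, arXiv:1811.02980.

\bibitem[FTW]{FTW} B. Firester, R. Tsiamis and Y. Wang, \emph{Uniqueness of cylindrical tangent cones $C_{p,q}\times\R$}, Calc. Var. Partial Differential Equations (2026).

\bibitem[HZ]{HZ} Y. Huang and X. Zhao, \emph{Cylindrical Simons cones at singular points and at infinity}, arXiv:2612.29313.

\bibitem[KN]{KN} D. Kinderlehrer and L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977).

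\bibitem[KW]{KW} D. Kriventsov and G. S. Weiss, \emph{Rectifiability, finite Hausdorff measure, and compactness for non-minimizing Bernoulli free boundaries}, Comm. Pure Appl. Math. 78 (2025); arXiv:2306.10131.

\bibitem[Ma]{Ma} L. Mazet, \emph{Minimal hypersurfaces asymptotic to Simons cones}, J. Inst. Math. Jussieu 16 (2017).

\bibitem[MZ]{MZ} F. Merle and H. Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. 51 (1998).

\bibitem[PZ]{PZ} D. Parise and J. J. Zhu, \emph{Uniqueness of free boundary minimal annuli}, arXiv:2609.17512.

\bibitem[Si1]{Si93} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).

\bibitem[Si2]{Si94} L. Simon, \emph{Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. 2 (1994).

\bibitem[Si3]{Si95} L. Simon, \emph{Rectifiability of the singular sets of multiplicity 1 minimal surfaces and energy minimizing maps}, Surveys in Differential Geometry, Vol. II (1995).

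\bibitem[SS]{SS} L. Simon and B. Solomon, \emph{Minimal hypersurfaces asymptotic to quadratic cones in $\R^{n+1}$}, Invent. Math. 86 (1986).

\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, Invent. Math. (2026).

\bibitem[U]{C33} \emph{Uniqueness of the tangent cone $C_{3,3}\times\R^k$}, preprint, arXiv:2612.27715.

\bibitem[We]{We} G. S. Weiss, \emph{Partial regularity for weak solutions of an elliptic free boundary problem}, Comm. Partial Differential Equations 23 (1998).

\end{thebibliography}
\end{document}
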